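\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\Mb}{\bar{M}}
\newcommand{\Ot}{\Oo\langle t\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
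\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\cond}{cond}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{The Oort conjecture for finite group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finite commutative group scheme in characteristic $p$. The
conductor of a ramified $G$-torsor over a curve is a lower bound for the
number of branch points of any lift to characteristic zero. We show that this
bound is attained for all torsors if and only if the Lie algebra of the
Cartier dual of $G$ has dimension at most one. It is then attained along every
flat lift of $G$. The proof tilts the lifting problem to a system of equations
in characteristic $p$.
\end{abstract}

\section*{Introduction}

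Let $X$ be a smooth, projective and connected curve over an algebraically
closed field $k$ of characteristic $p>0$, and let $G$ be a finite commutative
group scheme over $k$. By a {\em $G$-cover} of $X$ we mean a $G$-torsor $\xi$
over the function field of $X$. Let $R$ be a complete discrete valuation ring
of characteristic zero with residue field $k$, and let $\G$ be a {\em lift} of
$G$, i.e.\ a finite flat commutative group scheme over $R$ with special fiber
$G$. A {\em lift of $\xi$ along $\G$} consists of a finite extension $R'/R$, a
smooth projective lift $\X$ of $X$ over $R'$, a relative effective divisor
$\D\subset\X$, and a $\G$-torsor over $\X-\D$ whose reduction is generically
$\xi$. We ask how few branch points the generic fiber of such a lift can have.

Geometric class field theory attaches to $\xi$ a {\em conductor} at each point
of $X$. We shall see that the number of geometric branch points which
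specialize to a given point is at least the conductor at this point. We call a
lift {\em minimal} if equality holds at every point.

The first reason to look for minimal lifts is the lifting problem for Galois
covers. If $G$ is a cyclic group, a lift has good reduction precisely if it is
minimal and all its quotients are minimal. The existence of such a lift is the
Oort conjecture. It was proved for $\ZZ/p$ in \cite{SOS}, for $\ZZ/p^2$ in
\cite{GM}, and in general by Obus--Wewers \cite{OW} and Pop \cite{Pop}.

The second reason is the stable reduction of covers. Where a cover becomes
inseparable, its reduction is often a torsor under an infinitesimal group
scheme, see \cite{Henrio}, \cite{Saidi}, \cite{Tossici}. The cover is then a
singular, possibly nonreduced, curve with a group scheme action, and one wants
to know which of these curves arise from characteristic zero. Wewers
\cite{Wewers} developed the deformation theory of such curves with both
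problems in mind, and expected that group schemes would shed light on the
obstructions found by Bertin and M\'ezard \cite{BM}. He applied his theory to
extensions of a tame group by $\mu_p^s$, which have no higher cohomology.

We treat all commutative group schemes. Write $G^D$ for the Cartier dual of
$G$ and set
\[
   d(G):=\dim_k\Lie(G^D).
\]

\begin{mainthm}
The following conditions are equivalent.
\begin{itemize}
\item[\rm(a)] $d(G)\leq 1$.
\item[\rm(b)] Every $G$-cover of every curve has a minimal lift along every
  lift of $G$.
\item[\rm(c)] Every $G$-cover of $\PP^1_k$ has a minimal lift along at least
  one lift of $G$.
\end{itemize}
\end{mainthm}

For constant $G$, Condition (a) says that the $p$-Sylow subgroup is cyclic. It
also holds for all finite subgroup schemes of elliptic curves, ordinary or
supersingular, and for the duals of the finite subgroup schemes of one
dimensional formal groups of any height. It is insensitive to factors of
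multiplicative type. It fails for $\alpha_{p^2}$ and for
$\alpha_p\times\ZZ/p$. We prove three more precise statements.
\begin{itemize}
\item If $d(G)\leq1$, the lift can be made minimal simultaneously for all
  members of a chain of quotients of $\G$ (Theorem \ref{chainthm}).
\item If $d(G)\leq 1$, local lifts can be made equivariant under a tame cyclic
  group, under a congruence condition on the conductors (Theorem
  \ref{localthm}).
\item For every $\G$ of $p$-power order, the branch points and inertia
  elements of the local lifts of a given cover are characterized by
  congruences in characteristic $p$ (Theorem \ref{critthm}).
\end{itemize}
For constant groups the first two statements give back the Oort conjecture and
its generalization to $\ZZ/p^n\rtimes\ZZ/m$, proposed by Obus \cite{Obus}. The
latter is the subject of recent preprints of Hayashi \cite{Hayashi} and
Kalita--Ray \cite{KR}. We do not use any of these results, and the constant
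case needs no separate argument.

To our knowledge, earlier lifting results for nonconstant $G$ mainly concern
group schemes of order $p$ (\cite{Henrio}, \cite{Saidi}), linearly reductive
group schemes (\cite{Wewers}, \cite{Otabe}), and torsors under group schemes
with $\dim\Lie(G)\leq 1$ (\cite{AG}). Note that (a) is a condition on the dual
of $G$.

\vspace{1ex}
The paper has two parts. The first (\S\ref{cond}--\ref{locglob}) reduces the
problem to a disk. In \S\ref{cond} we describe polar parts of covers and their
conductors. In \S\ref{locglob} we prove a local-global principle. Torsors
under infinitesimal group schemes are not rigid away from the branch locus, so
local lifts cannot simply be patched. We let the curve $\X$ move, and use the
codimension of the $p$-rank strata of $M_g$.

The second part (\S\ref{tilt}--\ref{main}) solves the local problem. In
characteristic zero, an abelian cover of the line is given by branch points
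$a_i$ and inertia elements $e_i$. In \S\ref{tilt} we choose tilts $a_i^\flat$
of the branch points and form the Witt vector power sums
\[
   c_j=\sum_i e_i\otimes[a_i^\flat]^j.
\]
The cover has a $\G$-torsor as its model if and only if the $c_j$ lie in a
certain module $M(\G)$, and their residues determine its reduction. The
sequence $(c_j)$ is in turn characterized by a linear recurrence and the
relation $c_{pj}=\varphi(c_j)$. In \S\ref{local} we count these equations and
the dimension of their solution set over $k$. If $d(G)\leq1$ they define a
flat complete intersection, so every solution lifts. The Main Theorem is
deduced in \S\ref{main}. An appendix contains two estimates from semilinear
algebra.

Several ingredients have precursors. Power sum equations for branch points
occur in \cite{Henrio}, \cite{BW} and \cite{Obus}, and their solutions are
lifted by flatness in \cite{KR} and \cite{Hayashi}. Deformation in equal
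characteristic is the main tool of \cite{Pop}. Our use of the Artin--Hasse
exponential is related to \cite{Pulita}. The module $M(\G)$ is modeled on the
modules of Breuil, Kisin and Fargues (\cite{Kisin}, \cite{SW}; compare also
\cite{Hattori}), but we construct it directly from torsors on the disk.


\section{Polar parts and conductors} \label{cond}

In this section we attach to the polar part of a $G$-cover a sequence of
coefficients, and show that the conductor is the length of this sequence.

\subsection{} \label{cond1}

All group schemes are commutative, cohomology is taken in the fppf topology,
and torsors are written additively. A finite flat group scheme $G$ has a
standard resolution
\begin{equation} \label{res}
   0\to G\to B\to B'\to 0,
\end{equation}
where $B$ is the Weil restriction of $\GG_m$ from $G^D$ to the base. The
groups $B$ and $B'$ are smooth and affine, with connected fibers of the same
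dimension. Let $q\geq1$ be an integer which kills $G$. For a homomorphism
$e:\mu_q\to G$ and a unit $u$, we write $e\{u\}$ for the $G$-torsor induced by
$e$ from the Kummer torsor of $u$. We set $T_0:=\Hom(\mu_q,G)$. This group is
independent of $q$ and is an exact functor of $G$.

\begin{lem} \label{exactlem}
Let $\Lambda$ be $k[t]$, or the henselization or completion of $k[x]$ at $0$,
or the fraction field of one of the last two rings. Then
$G\mapsto H^1(\Lambda,G)$ is exact.
\end{lem}

\begin{proof}
The functor $G(\Lambda)=G(k)$ is exact, so $H^1$ is left exact. A smooth
connected affine group over $k$ is an iterated extension of copies of $\GG_a$
and $\GG_m$, and therefore has no $H^1$ over $\Lambda$. If $G'\subset G$, then
$G/G'$ is the kernel of $B/G'\to B'$. Hence $H^1(\Lambda,G)$ and
$H^1(\Lambda,G/G')$ are compatible quotients of $B'(\Lambda)$.
\end{proof}

\subsection{} \label{cond2}

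For $\chi\in H^1(k[t],G)$, $j\geq1$ and $a\in k$, set $V_j\chi:=\chi(t^j)$ and
$\langle a\rangle\chi:=\chi(at)$. Let $F_j\chi$ be the trace of $\chi$ along
$t\mapsto t^j$ (\cite{SGA4}, XVII.6.3). Every $\chi$ is the pullback of
\eqref{res} by a curve $\gamma:\Aa^1\to B'$ with $\gamma(0)=0$, and our
operators are induced by the operators of Cartier theory on curves. So
$F_iF_j=F_{ij}$, $F_jV_j=j$, $F_j\langle a\rangle=\langle a^j\rangle F_j$, and
$F_iV_j=V_jF_i$ for coprime $i,j$.

Let $U_N$ be the algebraic group $(k[y]/y^N)^\times$ and $U_N^1$ its subgroup
of principal units. The latter is a generalized Jacobian of $\PP^1$. By
Rosenlicht's theorem (\cite{Serre}, Chapters III and V), $\gamma$ is, for
large $N$, the image of the curve $1-yt$ under a homomorphism $U_N^1\to B'$.
Since
\begin{equation} \label{Fj}
   F_j(1-yt)=1-y^jt,
\end{equation}
we have $F_j\chi=0$ for large $j$. The group $H^1(k[t],G)$ is killed by a
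power of $p$. We can therefore form Cartier's projector
\[
   \eps:=\sum_{p\nmid i}\frac{\mu(i)}{i}\,V_iF_i,
\]
where $\mu$ is the M\"obius function. It commutes with $F_p$ and
$\langle a\rangle$. We denote its image by $D(G)$, and call
$\chi_j:=\eps F_j\chi\in D(G)$ the {\em $j$th coefficient} of $\chi$. M\"obius
inversion gives
\begin{equation} \label{decomp}
   F_j\chi=\sum_{p\nmid i}\frac1i\,V_i\chi_{ij},\qquad \chi_{pj}=F_p\chi_j.
\end{equation}
The functor $D$ is a direct summand of an exact functor, so it is exact. It
vanishes on groups of multiplicative type. If $G$ is the kernel of
$z\mapsto z^p+bz$ on $\GG_a$, i.e.\ $\alpha_p$ or $\ZZ/p$, then $D(G)\cong k$
consists of the torsors $z^p+bz=at$, $a\in k$.

\begin{lem} \label{Vlem}
Let $G_1\subset G$ be the kernel of the Verschiebung. Then $G_1$ is unipotent
of order $p^{d(G)}$, and the kernel of $F_p$ on $D(G)$ is $D(G_1)$.
\end{lem}

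\begin{proof}
By duality, $G_1$ has the same order as the kernel of Frobenius on $G^D$. It
is unipotent because its Verschiebung vanishes. Let $f$ be the relative
Frobenius of $\Aa^1$ and $V$ the Verschiebung of $B'$. For a curve $\gamma$ in
$B'$ we have $(F_p\gamma)\circ f=p\gamma=V\circ\gamma^{(p)}\circ f$. Hence
$F_p\chi$ is the image of $\chi^{(p)}$ under the Verschiebung $G^{(p)}\to G$.
Now use the exactness of $D$.
\end{proof}

\subsection{} \label{cond3}

The group of {\em polar parts} is
\[
   \Pol(G):=H^1(k((x)),G)/H^1(k[[x]],G).
\]
The map
\begin{equation} \label{polar}
   T_0\oplus H^1(k[t],G)\longrightarrow\Pol(G),\qquad
   (r,\chi)\longmapsto r\{x\}+\chi(1/x)
\end{equation}
is bijective. Indeed, both sides are exact in $G$, and for the simple groups
$\mu_l$, $\mu_p$, $\alpha_p$, $\ZZ/p$ the claim is read off from their
equations. The same argument applies to the henselization. Thus $\Pol(G)$ is
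also the group $H^2$ of $G$ with support in a point of $X$ with local
parameter $x$.

Given $\beta=(r,\chi)\in\Pol(G)$, we set $\beta_0:=r$ and $\beta_j:=\chi_j$
for $j\geq1$.

\begin{defn}
The {\em conductor} $\cond(\beta)$ is the least $N\geq0$ such that $\beta$ is
the class of the pullback of an extension of $U_N$ by $G$ along the point
$x-y\in U_N(k((x)))$.
\end{defn}

A change of parameter multiplies $x-y$ by a unit of $k[[x,y]]$, so it does not
change the conductor. This is the local form of the notion of modulus for
torsors, see \cite{CO} and also \cite{RS}. For constant $G$ it is the
conductor of class field theory \cite{Serre}: for a ramified cover, one plus
the highest upper jump.

\begin{lem} \label{condlem}
We have $\cond(\beta)\leq N$ if and only if $\beta_j=0$ for all $j\geq N$.
\end{lem}

\begin{proof}
We may assume that $N\geq1$. We have $U_N=\GG_m\times U_N^1$,
$\Ext^1(\GG_m,G)=T_0$, and $x-y=x(1-yt)$ with $t=1/x$. By \eqref{decomp}, we
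must show that $\chi$ comes from an extension of $U_N^1$ if and only if
$F_j\chi=0$ for all $j\geq N$. One direction follows from \eqref{Fj}.

For the other, write $\chi$ as the pullback of an extension of $U^1_{N'}$ with
$N'\geq N$, and let $J$ be the kernel of $U_{N'}^1\to U_N^1$. The map
$(t_j)\mapsto\prod_{N\leq j<N'}(1-y^jt_j)$ is an isomorphism of varieties
$\Aa^{N'-N}\cong J$. As a torsor, the restriction of the extension to $J$ is
the sum of the $(F_j\chi)(t_j)$, so it is trivial. A section through the
origin is a homomorphism, because $J\times J$ is reduced and connected and $G$
is finite. Hence the extension splits over $J$ and descends to $U_N^1$.
\end{proof}


\section{The local-global principle} \label{locglob}

We now fix $R$ and a lift $\G$ of $G$. The main result of this section is
Theorem \ref{lgthm}, which says that lifts of the polar parts of $\xi$ can be
realized by a global lift.

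\subsection{} \label{lg1}

Let $C$ be the completed algebraic closure of the fraction field of $R$, with
valuation ring $\Oo$ and maximal ideal $\m$. Set $T=T(\G):=\Hom(\mu_q,\G_C)$.
Homomorphisms $\mu_q\to G$ lift uniquely to $\G$, so $T_0\subset T$.

Let $R'/R$ be a finite extension and $P\in R'[x]$ a {\em distinguished}
polynomial, i.e.\ a monic polynomial which reduces to a power of $x$. Let
$\D\subset\Aa^1_{R'}$ be its divisor.

\begin{defn}
A {\em local lift} of $\beta\in\Pol(G)$ is a class
$\tilde\beta\in H^2_{\D}(\Aa^1_{R'},\G)$, for some $R'$ and $P$, which reduces
to $\beta$. The components of its image in
$H^2_{\D}(\Aa^1_C,\G)=\bigoplus_{a\in\D(C)}T$ are its {\em inertia elements}.
The points at which they are nonzero are its {\em branch points}.
\end{defn}

Signs are chosen so that the boundary of $e\{x-a\}$ has inertia element $e$ at
$a$. We enlarge $R'$ and $\D$ whenever convenient.

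The flat cohomology of $\G$ is the \'etale hypercohomology of $B\to B'$, so it
satisfies \'etale excision. Let $\X$ be a smooth projective curve over a
complete local base, and let $x$ be a function which lifts a local parameter
at a point of the special fiber. Then $x$ identifies the henselizations of
$\X$ and $\Aa^1$. It therefore identifies relative divisors concentrated at
this point with distinguished polynomials, and it identifies the cohomology
groups with support in these divisors. In particular, a lift of $\xi$ induces
a local lift of each polar part of $\xi$, with the same branch points.

\begin{thm}[Local-global principle] \label{lgthm}
Suppose that $d(G)\leq 1$, or that $X=\PP^1_k$. Let $\xi$ be a $G$-cover of
$X$. Fix a finite set of points outside of which $\xi$ has no polar part. At
each of these points fix a local parameter and a local lift of the polar part.
Then $\xi$ has a lift along $\G$ which is a torsor away from the given points
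and which induces the given local lifts, with respect to suitable lifts of the
parameters. If $X=\PP^1_k$, the lifts of the parameters to $\PP^1_R$ can be
prescribed.
\end{thm}

\subsection{Proof of Theorem \ref{lgthm}} \label{lg2}

We may assume that the local lifts are defined over $R$. Let $g$ be the genus
of $X$ and $\X\to S=\Spec R[[u_1,\ldots,u_h]]$ its versal deformation. If
$g=1$ we fix an origin, and if $g=0$ we take $h=0$. Lift the local parameters
to $\X$. By excision, the local lifts define a relative divisor $\D\subset\X$
and a class in $H^2_\D(\X,\G)$. This class is represented by a $\G$-gerbe
$\mathfrak{G}$ over $\X$ together with a section $s_0$ over $\X-\D$.

Let $\Sigma\to S$ be the stack of sections of $\mathfrak{G}$. A section $s$
gives a torsor $s_0-s$ on the complement of $\D$ whose boundary is the given
class. The cover $\xi$ extends to a torsor on $X-\D$ with the right boundary,
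so it comes from a point $\sigma\in\Sigma(k)$. We have to lift $\sigma$ to a
finite extension of $R$.

Let $\Sigma_B$ be the stack of sections of the $B$-gerbe induced from
$\mathfrak{G}$, and $\Bun_{B'}$ the stack of $B'$-torsors on $\X$. Both are
algebraic and locally of finite presentation over $S$, because they are Weil
restrictions of stacks with affine diagonal along a proper flat morphism
(\cite{HR}, Theorem 1.3). Their deformations are governed by the cohomology of
the trivial bundles $\Lie B\otimes\Oo_\X$ and $\Lie B'\otimes\Oo_\X$. So both
are smooth over $S$, of the same relative dimension $(g-1)\dim B$. By
\eqref{res} there is a morphism $\Sigma_B\to\Bun_{B'}$ whose fiber over the
trivial torsor is $\Sigma$.

Choose a smooth chart $W'\to\Bun_{B'}$ and a lift $S\to W'$ of the trivial
torsor. Then choose a smooth chart
\[
   W\longrightarrow\Sigma_B\times_{\Bun_{B'}}W',
\]
of relative dimension $v$, and a $k$-point $w$ of $W$ above $\sigma$. If $c$
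is the relative dimension of $W'$ over $S$, then $W$ is smooth over $S$ of
relative dimension $c+v$. Near $w$, the scheme $Y:=W\times_{W'}S$ is cut out
of $W$ by $c$ equations. It is smooth over $\Sigma$ of relative dimension $v$.

We claim that $\dim_wY_k\leq h+v$. Let $z$ be a geometric point of $S_k$, and
let $f(z)$ be the $p$-rank of $\X_z$. The fiber $\Sigma_z$ is either empty or
isomorphic to the stack of $G$-torsors on $\X_z$. The latter is a $G$-gerbe
over $\Hom(G^D,\Jac\X_z)$ (\cite{Raynaud}, Proposition 6.2.1). By Lemma
\ref{homlem} and our hypothesis,
\[
   \dim Y_z\leq v+d(G)\,(g-f(z))\leq v+g-f(z).
\]
On the other hand, the locus in $S_k$ where the $p$-rank is at most $f$ has
codimension $g-f$ (\cite{FG}, Theorem 2.3; for $g\leq 1$ this is classical).
Applying both facts at the image of the generic point of each component of
$Y_k$ proves the claim.

The regular local ring $\Oo_{W,w}$ has dimension $1+h+c+v$. By the claim, a
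uniformizer of $R$ and the $c$ equations of $Y$ are part of a system of
parameters. Complete this system by $h+v$ further elements. The quotient of
$\hat\Oo_{Y,w}$ by these elements is nonzero, finite and flat over $R$. It has
a point over a finite extension of $R$, and this point lifts $\sigma$. \qed

\begin{cor} \label{P1cor}
Let $\G$ be arbitrary. Suppose that $\beta=(r,\chi)$ has a local lift whose
branch points are among the distinct points $b_i\in\m$, with inertia elements
$e_i$. Then $\sum_ie_i=r$, and $\sum_ie_i\{1-b_it\}$ extends to a $\G$-torsor
over the restricted power series ring $\Ot$ with reduction $\chi$.
\end{cor}

\begin{proof}
Subtract the boundary of $r\{x\}$ to obtain a local lift of $(0,\chi)$, and
apply Theorem \ref{lgthm} to the cover $\chi(1/x)$ of $\PP^1$. We get a torsor
on $\PP^1-\D$. Over $C$, its inertia elements add up to zero and determine it.
\end{proof}


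\section{Tilting} \label{tilt}

In this section $\G$ is killed by $p^n$. We determine which Kummer covers of
the closed disk extend to $\G$-torsors, and we compute their reductions. The
result is Theorem \ref{critthm}.

\subsection{} \label{tilt1}

We let $\G$ vary over the finite flat group schemes over $\Oo$ which are
killed by $p^n$. By schematic closure, subgroups of $T(\G)$ correspond to flat
closed subgroups of $\G$. In particular, $\G$ is an iterated extension of
group schemes of order $p$. Set
\[
   \bH(\G):=H^1(\Ot,\G),\qquad
   \bK(\G):=H^1(C\langle t\rangle,\G)=T\otimes(1+\m t\Ot).
\]
Since $\Ot$ is integrally closed, $\bH$ is a subfunctor of $\bK$. The functor
$\bK$ is exact because $1+\m t\Ot$ is torsion free. The functor $\bH$ is exact
by the proof of Lemma \ref{exactlem}. Indeed, $\G(\Ot)=\G(C)$. Moreover, a
torsor over $\Ot$ under a smooth affine $\Oo$-group with connected fibers has
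a section over $k[t]$, and hence a section over $\Ot$ by Hensel's lemma.

The operators $V_j$, $F_j$ and $\langle a\rangle$, $a\in\Oo$, act on $\bK$.
They preserve $\bH$ and commute with the reduction map $\bH\to H^1(k[t],G)$.
Units close to $1$ are $p^n$th powers, so $\bK$ is generated by the classes
$e\{1-bt\}$, $b\in\m$. By \eqref{Fj}, each class is killed by $F_j$ for large
$j$. Therefore $\eps$ is defined on $\bK$, it preserves $\bH$, and
\eqref{decomp} holds.

\subsection{} \label{tilt2}

Let $C^\flat$ be the tilt of $C$, with valuation ring $\Oo^\flat$ and maximal
ideal $\m^\flat$, see \cite{SW}. It is a complete algebraically closed field
of characteristic $p$ with residue field $k$. There is a multiplicative
surjection $\Oo^\flat\to\Oo$, $a\mapsto a^\sharp$, which preserves absolute
values and residues. There is also Fontaine's ring homomorphism
$\theta:W(\Oo^\flat)\to\Oo$, with $\theta([a])=a^\sharp$. Set
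\[
   A:=W_n(\Oo^\flat),\qquad I:=\Ker(A\to W_n(k)),
\]
and let $\varphi$ be the Frobenius of $A$. As groups, $A$ and $I$ are
generated by the Teichm\"uller elements which they contain.

\begin{lem} \label{kappalem}
There is an additive map $\kappa:T\otimes I\to\bK$ such that
\[
   \kappa(e\otimes[a])=\eps\big(e\{1-a^\sharp t\}\big),\qquad a\in\m^\flat.
\]
Its image is $\eps\bK$. We have $\kappa\circ\varphi=F_p\circ\kappa$, and
$\kappa\circ[a]=\langle a^\sharp\rangle\circ\kappa$ for $a\in\Oo^\flat$.
\end{lem}

\begin{proof}
We have $\eps(e\{1-bt\})=e\{E(bt)\}$, where
\[
   E(t):=\prod_{p\nmid i}(1-t^i)^{\mu(i)/i}
       =\exp\Big(-\sum_{s\geq0}t^{p^s}/p^s\Big)\in\ZZ_p[[t]].
\]
Suppose that $\sum_in_i[a_i]=p^nw$ in $W(\Oo^\flat)$, with $n_i\in\ZZ$ and
$a_i\in\m^\flat$. We have to show that $\prod_iE(a_i^\sharp t)^{n_i}$ is a
$p^n$th power in $\Ot$. Choose a nonzero $\varpi\in\m^\flat$ which divides all
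$a_i$. Then $w=\sum_lp^l[b_l]$ with $\varpi\mid b_l$. Applying
$\theta\circ\varphi^s$ gives
\[
   \sum_in_i(a_i^\sharp)^{p^s}=p^n\sum_lp^l(b_l^\sharp)^{p^s}
\]
for all $s\geq0$. Comparing logarithms, we find
\[
   \prod_iE(a_i^\sharp t)^{n_i}=\Big(\prod_lE(b_l^\sharp t)^{p^l}\Big)^{p^n}.
\]
The product on the right converges in $1+\varpi^\sharp t\Ot$. So $\kappa$ is
well defined. The other assertions can be checked on generators, where they
are immediate.
\end{proof}

\begin{constr}
Define subgroups of $T\otimes A$ by
\[
   M^+(\G):=\kappa^{-1}(\bH(\G)),\qquad M=M(\G):=M^+(\G)+T_0\otimes A.
\]
By Lemma \ref{kappalem} they are $\varphi$-stable $A$-submodules, functorial
in $\G$. Clearly $T_0\otimes I\subset M^+$. It follows that
\[
   M\cap(T\otimes I)=M^+,\qquad M/M^+=T_0\otimes W_n(k).
\]
We set $\Mb:=M/IM$.
\end{constr}

\begin{prop} \label{Mprop}\
\begin{enumerate}
\item The functors $M$ and $\Mb$ are exact.
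\item If $\G$ is killed by $p$, then $M$ is a free $\Oo^\flat$-module. In
  general, $M\otimes_AW_n(C^\flat)=T\otimes W_n(C^\flat)$.
\item We have $\Mb=D(G)\oplus(T_0\otimes W_n(k))$, in such a way that the
  class of $c\in M^+$ is the reduction of $\kappa(c)$. On $D(G)$, the
  operators $\varphi$ and $[a]$ act as $F_p$ and $\langle a\rangle$.
\item The kernel of $\varphi$ on $\Mb$ is contained in $D(G)$ and has length
  $d(G)$.
\end{enumerate}
\end{prop}

\begin{proof}
The functor $M^+$ is the kernel of the surjection
$T\otimes I\to\eps\bK/\eps\bH$ of exact functors. So $M^+$ is exact, and so is
$M$. The ideal $I$ is the increasing union of the ideals $[\varpi]A$,
$0\neq\varpi\in\m^\flat$, and $T\otimes A$ has no $[\varpi]$-torsion. Hence
the functor $IM^+$ is exact. Since $I^2=I$, we have $IM=IM^+$. This proves
(i), and shows that
\[
   \Mb=M^+/IM^+\oplus(T_0\otimes W_n(k)).
\]
The reduction of $\kappa$ kills $IM^+$, because $\langle0\rangle=0$. We obtain
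a morphism of exact functors $M^+/IM^+\to D(G)$. To prove (ii) and (iii), it
now suffices to treat the case where $\G$ has order $p$.

By \cite{OT}, $\G$ is then the kernel of the $p$th power map from the group
scheme of units $1+\rho z$ to the group scheme of units $1+\rho^pz$, where
$\rho\in\Oo$ and $\rho^{p-1}\mid p$. So $T=\ZZ/p$, and $\bH$ consists of the
classes of the units $1+\rho^pf$, $f\in\Ot$. If $|\rho|=1$ then
$M^+=\m^\flat$, $M=\Oo^\flat$ and $M^+/IM^+=0=D(G)$.

Suppose that $|\rho|<1$. Then $T_0=0$, and the class of $1+\rho^pf$ reduces to
the torsor $z^p+bz=\bar f$, where $b$ is the residue of $p/\rho^{p-1}$. For
$c\in\m^\flat$, the class $\kappa(c)$ is represented by
\[
   E(c^\sharp t)\equiv1-c^\sharp t \pmod{(c^\sharp)^2}.
\]
If $|c^\sharp|\leq|\rho|^p$, this class lies in $\bH$, and $\bar f$ is the
residue of $-(c^\sharp/\rho^p)t$. Now let $|c^\sharp|>|\rho|^p$ and assume
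that $\kappa(c)\in\bH$. Then $E(c^\sharp t)=(1+u)^p(1+\rho^pf)$ with
$u\in\m t\Ot$. Up to terms of smaller norm, $(1+u)^p-1$ is equal to
$-c^\sharp t$. As $|c^\sharp|>|p|^{p/(p-1)}$, we must have
$\|u\|>|p|^{1/(p-1)}$. So $u^p$ is the dominant term of $(1+u)^p-1$, and $t$
is a $p$th power in $k[t]$, which is absurd. We conclude that
\begin{equation} \label{orderp}
   M=M^+=\{\,c\in\Oo^\flat : |c^\sharp|\leq|\rho|^p\,\}
\end{equation}
and that $M^+/IM^+\cong D(G)$. This proves (ii) and (iii).

Finally, $\varphi$ is bijective on $T_0\otimes W_n(k)$. By Lemma \ref{Vlem},
its kernel on $D(G)$ is $D(G_1)$. A composition series of $G_1$ gives a
filtration of $D(G_1)$ by submodules, with $d(G)$ quotients isomorphic to $k$.
\end{proof}

\subsection{The lifting criterion} \label{tilt3}

By Proposition \ref{Mprop} (iii) we may regard all coefficients $\beta_j$ of a
polar part $\beta=(r,\chi)$ as elements of $\Mb$. Given
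$a_1,\ldots,a_N\in\m^\flat$ and $e_1,\ldots,e_N\in T$, set
\[
   c_j:=\sum_ie_i\otimes[a_i]^j\in T\otimes A,\qquad
   P:=\prod_i(x-a_i^\sharp).
\]
We consider the following condition:
\begin{equation} \label{crit}
   c_j\in M\quad\text{and}\quad c_j\equiv\beta_j \pmod{IM},
   \qquad\text{for all } j\geq0.
\end{equation}

\begin{thm} \label{critthm}\
\begin{enumerate}
\item If \eqref{crit} holds, then $\sum_ie_i\{x-a_i^\sharp\}$ extends to a
  $\G$-torsor over $\Oo[x,1/P]$ with reduction $r\{x\}+\chi(1/x)$.
\item Conversely, suppose that the $a_i^\sharp$ are distinct, and that $\beta$
  has a local lift with inertia elements $e_i$ at $a_i^\sharp$ and no other
  branch points. Then \eqref{crit} holds.
\end{enumerate}
\end{thm}

\begin{proof}
Set $\tau:=\sum_ie_i\{1-a_i^\sharp t\}\in\bK$. By \eqref{Fj} we have
$\eps F_j\tau=\kappa(c_j)$ for $j\geq1$. By \eqref{decomp}, the conditions
\eqref{crit} for $j\geq1$ therefore say exactly that $\tau$ lies in $\bH$ and
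reduces to $\chi$. The condition for $j=0$ says that $\sum_ie_i=r$, as one
sees by mapping $\Mb$ to $T\otimes W_n(k)$. So (ii) is a restatement of
Corollary \ref{P1cor}.

To prove (i) we may assume that $N\geq 1$. The $p$-adic completion of
$\Oo[x,1/P]$ is $\Oo\langle x,x^{-1}\rangle$. Over this ring we have the
$\G$-torsor $r\{x\}+\tau(1/x)$. After inverting $p$, it is isomorphic to the
torsor $\sum_ie_i\{x-a_i^\sharp\}$, which is defined over $C[x,1/P]$. The two
torsors are given by finite locally free algebras, and they glue by the lemma
of Beauville and Laszlo \cite{BL}.
\end{proof}

\begin{cor} \label{boundcor}
Let $\G$ be of arbitrary order. A local lift of $\beta$ has at least
$\cond(\beta)$ branch points.
\end{cor}

\begin{proof}
Suppose that it has $N$ branch points. If $N=0$ then $r=0$, by Corollary
\ref{P1cor}. For the coefficients $\beta_j$ with $j\geq1$ we may replace $\G$
by its $p$-part, and then \eqref{crit} holds. The sequence $(c_j)$ satisfies
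the linear recurrence with characteristic polynomial $\prod_i(y-[a_i])$, which
is congruent to $y^N$ modulo $I$. Hence $c_j\in IM$ for $j\geq N$. Now apply
Lemma \ref{condlem}.
\end{proof}

\begin{rem}
For $\G=\ZZ/p$ we have $\rho=\zeta_p-1$ in \eqref{orderp}. Let $h$ be prime to
$p$ and let $c$ generate $M$. Take for the $a_i$ the $h$th roots of $c$, with
$e_i=1$, and the point $0$, with $e_i=-h$. Then $c_h=hc$, and all other $c_j$
lie in $IM$. This is the lift of an Artin--Schreier cover with $h+1$ branch
points found in \cite{SOS}.
\end{rem}


\section{Local lifts} \label{local}

We continue to assume that $\G$ is killed by $p^n$. In this section we solve
\eqref{crit} when $d(G)\leq1$. We keep track of a chain of subgroups and of a
tame symmetry. For the Main Theorem, the case $m=1$ and $s=0$ is sufficient.

\subsection{} \label{local1}

Let $m$ be prime to $p$. We identify the group $\Gamma:=\mu_m(k)$ with
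$\mu_m(R)$ and $\mu_m(\Oo^\flat)$, and suppose that it acts on $\G$. A torsor
or polar part $\tau$ is called {\em invariant} if $\zeta_*\tau$ is isomorphic
to the pullback of $\tau$ under $x\mapsto\zeta^{-1}x$, for all
$\zeta\in\Gamma$. The cardinality of a finite $\Gamma$-stable subset of $\m$
is congruent to $0$ or $1$ modulo $m$. Accordingly we fix $\delta\in\{0,1\}$,
with $\delta=0$ if $m=1$. We also fix $\Gamma$-stable flat closed subgroups
and integers
\[
   0=\Hh_0\subset\Hh_1\subset\cdots\subset\Hh_s\subset\G,\qquad
   N=N_0\geq N_1\geq\cdots\geq N_s\geq0,
\]
with $N_i\equiv\delta\pmod m$.

\begin{thm} \label{localthm}
Suppose that $d(G)\leq1$. Let $\beta=(r,\chi)$ be an invariant polar part
whose image modulo $\Hh_i$ has conductor at most $N_i$, for all $i$. Then
there exist a finite extension $R'/R$, distinguished polynomials
$P_i\in x^\delta R'[x^m]$ of degree $N_i$ with $P_s\mid\cdots\mid P_0$, and an
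invariant $\G$-torsor over $R'[x,1/P_0]$ such that
\begin{enumerate}
\item its reduction is $r\{x\}+\chi(1/x)$;
\item its inertia element at $b\in\m$ lies in $T(\Hh_i)$ whenever
  $P_i(b)\neq0$.
\end{enumerate}
\end{thm}

The proof occupies the rest of this section. We may assume that $N\geq1$.

\subsection{The equations} \label{local2}

Write $N=\delta+m\nu$. Let $\Lambda$ be a perfect $\Oo^\flat$-algebra. We
extend $\varphi$ to $W_n(\Lambda)[y]$ by $\varphi(y)=y^p$, and let
$\zeta\in\Gamma$ act by $y\mapsto[\zeta]y$. An element on which every $\zeta$
acts as $[\zeta]^j$ is said to have {\em weight} $j$. For $a\in\Lambda^\nu$
and $0\leq j\leq N$ we define a monic polynomial $Q_j$, of degree $j$ and
weight $j$, by $Q_0:=1$ and
\[
   Q_{\delta+mi+u}:=y^{\delta+u}\prod_{l=1}^i(y^m-[a_l]^m),\qquad 0\leq u<m.
\]
The polynomial $Q_{N_i}$ divides $\varphi(Q_{N_i})$. So $\varphi$ acts on
$W_n(\Lambda)[y]/(Q_N)$ and preserves the ideal $(Q_{N_i})$. This ideal has
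the basis $Q_j$, $N_i\leq j<N$.

Write $M_\Lambda:=M\otimes_AW_n(\Lambda)$. Let $Z(\Lambda)$ be the set of
pairs $(a,\lambda)$, where $a\in\Lambda^\nu$ and
\[
   \lambda:W_n(\Lambda)[y]/(Q_N)\longrightarrow M_\Lambda
\]
is a $W_n(\Lambda)$-linear map with the following properties:
\begin{itemize}
\item[(1)] $\lambda$ is $\Gamma$-equivariant and maps $(Q_{N_i})$ into
  $M(\Hh_i)_\Lambda$, for all $i$;
\item[(2)] $\lambda\circ\varphi=\varphi\circ\lambda$.
\end{itemize}

\begin{lem} \label{eqlem}
For some $\ell$, the functor $Z$ is represented on perfect algebras by a
closed subscheme of $\Aa^{\nu+\ell}_{\Oo^\flat}$ which is defined by $\ell$
equations.
\end{lem}

\begin{proof}
Call an $A$-module $L$ {\em good of rank $l$} if it has a filtration with $l$
quotients isomorphic to $\Oo^\flat$. Since $W_n(\Lambda)$ and $A$ are flat
over $\ZZ/p^n$, we have ${\rm Tor}_1^A(\Oo^\flat,W_n(\Lambda))=0$. So exact
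sequences of good modules remain exact after base change to $\Lambda$.
Moreover, if $v_1,\ldots,v_l\in L$ lift generators of the quotients, then
$(z_i)\mapsto\sum_i[z_i]v_i$ is a functorial bijection
$\Lambda^l\to L_\Lambda$.

Let $\Hh$ be a $\Gamma$-stable flat subquotient of $\G$. Filter it by the
closures of the subgroups $p^iT(\Hh)$. By Proposition \ref{Mprop} (i) and
(ii), each weight space of $M(\Hh)$ is good. The weight spaces for $j$ and
$pj$ have the same rank, because $\varphi$ is a bijection between them over
$W_n(C^\flat)$.

For $0\leq j<N$ set $\Hh(j):=\Hh_i$, where $i$ is minimal with $N_i\leq j$. If
there is no such $i$, set $\Hh(j):=\G$. Let $L_j$ and $L_j'$ be the weight
spaces of $M(\Hh(j))$ for $j$ and $pj$, and let $\ell_j$ be their common rank.
A map $\lambda$ satisfying (1) is the same as a choice of elements
$\lambda(Q_j)\in(L_j)_\Lambda$. It satisfies (2) if and only if the elements
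\[
   \lambda(\varphi Q_j)-\varphi\lambda(Q_j)\in(L_j')_\Lambda,
   \qquad 0\leq j<N,
\]
vanish. These are $\ell:=\sum_j\ell_j$ equations in $\nu+\ell$ variables. They
are functorial in $\Lambda$, so they are given by elements of the perfection
of the polynomial ring. After replacing the variables by suitable $p$-power
roots, they become polynomials.
\end{proof}

We denote this subscheme again by $Z$. The next lemma is the only step of the
proof in which the hypothesis $d(G)\leq1$ is used.

\begin{lem} \label{dimlem}
The special fiber $Z_k$ has dimension at most $\nu$.
\end{lem}

\begin{proof}
Let $a\in k^\nu$. Suppose that the $a_l^m$ take $h$ distinct nonzero values,
with multiplicities $w_1,\ldots,w_h$, and that they take the value zero $w_0$
times. The set of all $a$ with given $h$ has dimension $h$. So it suffices to
show that the fiber of $Z_k$ over $a$ has dimension at most $\nu-h$.

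The ring $W_n(k)[y]/(Q_N)$ is the product of local rings
$W_n(k)[y]/(y-[b])^w$, each of which is stable under $\varphi$. By
equivariance, $\lambda$ is determined by its restrictions to one factor in
each $\Gamma$-orbit. The unit element of a factor is sent to a
$\varphi$-invariant element of $\Mb$. There are finitely many of these,
because $\varphi$ is locally nilpotent on $D(G)$.

Consider a factor with $b\neq0$ and $w=w_i$. The ideal $(y-[b])$ is
$\varphi$-stable and free of rank $w_i-1$. The values of $\lambda$ on a basis
of this ideal form a vector $v\in\Mb^{w_i-1}$ which satisfies an equation
$\varphi(v)=\psi(v)$, with $\psi$ linear. By Lemma \ref{semilem} and
Proposition \ref{Mprop} (iv), the solutions have dimension at most $w_i-1$.

Now consider the factor $W_n(k)[y]/(y^{\delta+mw_0})$. For $j\geq1$ the
element $\lambda(y^j)$ has weight $j$, and
$\varphi\lambda(y^j)=\lambda(y^{pj})$. So $\lambda(y^j)$ is determined by
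$\lambda(y^{pj})$ up to an element of $\Ker\varphi$ of weight $j$. The module
$\Ker\varphi$ has length at most one, so it lies in a single weight space. At
most $w_0$ of the integers $1\leq j<\delta+mw_0$ lie in a given class modulo
$m$. By descending induction on $j$, this factor contributes at most $w_0$ to
the dimension.

The total is at most $w_0+\sum_{i=1}^h(w_i-1)=\nu-h$.
\end{proof}

\begin{cor} \label{liftcor}
The reduction map $Z(\Oo^\flat)\to Z(k)$ is surjective.
\end{cor}

\begin{proof}
Let $z\in Z(k)$. By Lemma \ref{dimlem} we can add $\nu$ equations so as to
obtain a subscheme $Z'\subset Z$ which has $z$ as an isolated point of its
special fiber. The reductions of the $\nu+\ell$ equations of $Z'$ form a
regular sequence at $z$. Hence $Z'$ is flat over $\Oo^\flat$ at $z$
(\cite{EGA}, 11.3.8). Since $\Oo^\flat$ is henselian, $\Oo_{Z',z}$ is finite
and flat over $\Oo^\flat$. It has a point with values in the algebraically
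closed field $C^\flat$. This point is integral and reduces to $z$.
\end{proof}

\subsection{Proof of Theorem \ref{localthm}} \label{local3}

The polar part $\beta$ defines a $k$-point of $Z$, with $a=0$ and
$y^j\mapsto\beta_j$. Indeed, the invariance of $\beta$ means that $\beta_j$
has weight $j$. By Lemma \ref{condlem} we have $\beta_j\in\Mb(\Hh_i)$ for
$j\geq N_i$, and in particular $\beta_j=0$ for $j\geq N$. By \eqref{decomp} we
have $\beta_{pj}=\varphi(\beta_j)$. Lift this point to
$(a,\lambda)\in Z(\Oo^\flat)$, using Corollary \ref{liftcor}. Then
$a_l\in\m^\flat$, and $c_j:=\lambda(y^j)\in M$ reduces to $\beta_j$ for all
$j\geq0$.

We claim that the $c_j$ are power sums. Extend scalars to obtain
\[
   \lambda:W_n(C^\flat)[y]/(Q_N)\longrightarrow T\otimes W_n(C^\flat).
\]
The source is the product of rings $W_n(C^\flat)[y]/(y-[b])^w$, where $b$ runs
over the distinct elements among the $\zeta a_l$ (and $0$, if $\delta=1$). In
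such a factor the ideal $J=(y-[b])$ satisfies $\varphi(J)\subset pJ+J^p$. So
$J$ is killed by a power of $\varphi$. Since $\varphi$ is injective on the
target, $\lambda(J)=0$. The image $e_b$ of the unit element of the factor is
fixed by $\varphi$, so it lies in $T$. Therefore
\[
   c_j=\sum_be_b\otimes[b]^j,\qquad j\geq0,
\]
as claimed. Property (1) shows that $\zeta_*e_{\zeta b}=e_b$, and that
$e_b\in T(\Hh_i)$ unless $y-[b]$ divides $Q_{N_i}$.

Set $P_i:=x^\delta\prod_l(x^m-(a_l^\sharp)^m)$, where
$1\leq l\leq(N_i-\delta)/m$. By Theorem \ref{critthm} (i), the Kummer torsor
$\sum_be_b\{x-b^\sharp\}$ extends to a $\G$-torsor over $\Oo[x,1/P_0]$ with
the required reduction.

It remains to descend to a finite extension of $R$. Enlarge $R$ so that $\mu_q$
and $\G$ have constant generic fibers. The points $b^\sharp$, the torsor, and
its identification with the Kummer torsor after inverting $p$, are defined
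over a finitely generated $R$-subalgebra $R_1\subset\Oo$. As $R_1$ is flat
over $R$, the reduction map $R_1\to k$ lifts to a map $R_1\to R'$, with $R'/R$
a finite extension (\cite{EGA}, \S14.5). Specialize along this map. The
generic fiber of the resulting torsor is given by the same Kummer formula, so
it is invariant and satisfies (ii). The torsor itself is invariant because
$R'[x,1/P_0]$ is normal. \qed


\section{Minimal lifts} \label{main}

We now combine the local results with the local-global principle. In this
section $G$ has arbitrary order.

\subsection{} \label{main1}

The following theorem contains the implication (a)$\Rightarrow$(b) of the Main
Theorem.

\begin{thm} \label{chainthm}
Suppose that $d(G)\leq1$. Let $\G$ be a lift of $G$ and
$0=\Hh_0\subset\cdots\subset\Hh_s\subset\G$ a chain of flat closed subgroups.
Then every $G$-cover $\xi$ of $X$ has a lift along $\G$ whose quotient by
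$\Hh_i$ is minimal for all $i$.
\end{thm}

\begin{proof}
Let $\beta$ be a nonzero polar part of $\xi$, and let $N_i$ be the conductor
of its image modulo $\Hh_i$. Apply Theorem \ref{localthm}, with $m=1$, to the
$p$-parts of $\G$ and $\beta$. The prime-to-$p$ part of $\beta$ has the form
$r'\{x\}$. We lift it to $r'\{x-b\}$, where $b$ is a common root of those
$P_i$ which have positive degree. The boundary of the sum of the two torsors
is a local lift of $\beta$. Its image modulo $\Hh_i$ has at most $N_i$ branch
points, and hence exactly $N_i$ by Corollary \ref{boundcor}. By Theorem
\ref{lgthm}, these local lifts come from a lift of $\xi$.
\end{proof}

Every finite commutative group scheme over $k$ has a lift, by Oort and Mumford
\cite{OM}. So (b) implies (c). The next proposition completes the proof of the
Main Theorem.

\begin{prop} \label{converse}
If $d(G)\geq2$, there is a $G$-cover of $\PP^1_k$ which has no minimal lift
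along any lift of $G$.
\end{prop}

\begin{proof}
Let $\Omega$ be the set of nonzero elements of $D(G)$ which are killed by
$F_p$. For $\chi\in\Omega$ the polar part $(0,\chi)$ has conductor $2$. The
group $k^\times$ acts on $\Omega$ by the operators $\langle a\rangle$. By
Proposition \ref{Mprop}, applied to any one lift of the $p$-part of $G$, the
set $\Omega\cup\{0\}$ is a $W(k)$-module of length at least $2$, on which
$k^\times$ acts by Teichm\"uller scalars. So there are infinitely many orbits.
Let $|G|$ be the order of $G$. Choose $\chi^{(0)},\ldots,\chi^{(|G|)}\in\Omega$
in distinct orbits and distinct points $x_i\in k$, and set
\[
   \xi:=\sum_i\chi^{(i)}\big(1/(x-x_i)\big).
\]

Suppose that $\xi$ has a minimal lift along $\G$. Then each $(0,\chi^{(i)})$
has a local lift with two branch points. After a translation which reduces to
the identity, one of them is $0$. Pass to the $p$-part of $\G$. By Theorem
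\ref{critthm} (ii), $\chi^{(i)}$ is the class of an element
$e_i\otimes[a_i]\in M$, with $e_i\in T$ and $a_i\in\m^\flat$. Since $T$ has at
most $|G|$ elements, we have $e_i=e_j$ for some $i\neq j$. We may assume that
$a_j=ua_i$ with $u\in\Oo^\flat$. Then
$\chi^{(j)}=\langle\bar u\rangle\chi^{(i)}$, contrary to our choice.
\end{proof}

\begin{rem}
For a noncyclic constant group, a lift with good reduction may have more
branch points than the conductor. So Proposition \ref{converse} does not
conflict with the fact that all actions of $(\ZZ/2)^2$ on smooth curves in
characteristic $2$ lift.
\end{rem}

\subsection{} \label{main2}

To finish, we spell out two special cases. The first concerns covers without
polar parts, which are the same as homomorphisms $G^D\to\Jac X$.

\begin{cor}
Let $\Hh$ be a finite flat commutative group scheme over $R$ whose special
fiber $H$ has a Lie algebra of dimension at most one. For every homomorphism
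$H\to\Jac X$ there is a lift $\X$ of $X$, over a finite extension of $R$, such
that the homomorphism lifts to $\Hh\to\Jac\X$.
\end{cor}

\begin{proof}
Apply Theorem \ref{lgthm} to $\G:=\Hh^D$ and the empty set of points.
\end{proof}

The second case is that of constant groups. Let $L/k((x^m))$ be a Galois
extension with group $\ZZ/p^n\rtimes\ZZ/m$, and let $u_1<\cdots<u_n$ be the
upper jumps of $L/k((x))$. If the group is cyclic, then $m\mid u_i$ for all
$i$. If it is not cyclic, the vanishing of the Bertin obstruction means that
$u_i\equiv-1\pmod m$ for all $i$, see \cite{Obus}. In both cases Theorem
\ref{localthm} applies to $\G=\ZZ/p^n$, with $\Hh_i$ the subgroup of order
$p^i$ and $N_i=u_{n-i}+1$, for $0\leq i<n$. It gives an invariant cyclic cover
of the open disk whose quotient of degree $p^i$ has exactly $u_i+1$ branch
points. So the generic and the special different have the same degree. By the
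criterion of \cite{GM}, the normalization of $R'[[x]]$ in this cover is a
power series ring, and it carries a lift of the given action. Thus the lifting
theorems for cyclic and metacyclic groups quoted in the introduction are the
\'etale case of Theorem \ref{localthm}.


\appendix

\section{Semilinear equations} \label{app}

Here $k$ is any algebraically closed field of characteristic $p$, and $\sigma$
is the Frobenius of $W(k)$. We regard a $W(k)$-module of finite length as a
perfect algebraic group. Its dimension is equal to its length.

\subsection{}

\begin{lem} \label{semilem}
Let $L$ be a $W(k)$-module of finite length and $\varphi:L\to L$ a
$\sigma$-linear map. For finitely many $s\geq0$ let $\psi_s:L\to L$ be
$\sigma^{-s}$-linear. Then
\[
   \dim\Ker\Big(\varphi-\sum_s\psi_s\Big)\leq{\rm length}\,\Ker\varphi.
\]
\end{lem}

\begin{proof}
Consider the family of subgroups
\[
   K_z:=\Big\{\,v\in L : \varphi(v)=\sum_s[z^{p-p^{-s}}]\,\psi_s(v)\,\Big\}
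\]
over the perfect affine line. For $z\neq0$, multiplication by $[z]$ maps $K_1$
isomorphically onto $K_z$. The fiber $K_0$ is $\Ker\varphi$. The dimension of
the fibers is upper semicontinuous along the zero section, so
$\dim K_1\leq\dim K_0$.
\end{proof}

\subsection{}

\begin{lem} \label{homlem}
Let $H$ be a finite commutative group scheme over $k$, and let $J$ be an
abelian variety of dimension $g$ and $p$-rank $f$. Then the scheme $\Hom(H,J)$
has dimension at most $(g-f)\dim\Lie H$.
\end{lem}

\begin{proof}
The \'etale and multiplicative parts of $H$ admit only finitely many
homomorphisms to $J$. So we may assume that $H$ and $H^D$ are connected. Let
$L$ be the contravariant Dieudonn\'e module of $H$. The kernel and the
cokernel of $F$ on $L$ have length $\dim\Lie H$. Let $\mathbf{M}$ be the
Dieudonn\'e module of the local-local part of $J[p^\infty]$. Then
$\Hom(H,J)(k)=\Hom_{F,V}(\mathbf{M},L)$, compatibly with extensions of $k$.

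The operator $V$ is topologically nilpotent on $\mathbf{M}$, and
$\mathbf{M}/V\mathbf{M}$ has dimension $g-f$. Let $m_1,\ldots,m_{g-f}$ lift a
basis. A homomorphism $\mathbf{M}\to L$ is determined by the vector
$v\in L^{g-f}$ of the images of the $m_i$. We can write
$Fm_i=\sum_{s\geq0}\sum_jV^s[c_{sij}]m_j$. So $v$ satisfies an equation
$Fv=\sum_s\psi_s(v)$ with $\psi_s$ a $\sigma^{-s}$-linear map. The sum is
finite because $V$ is nilpotent on $L$. Now apply Lemma \ref{semilem}.
\end{proof}


\end{document}
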